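\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\flux}{\mathrm{Flux}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^2_{#1}}}

\begin{document}

\title[A Milnor--Wood inequality for the flux]{A sharp Milnor--Wood inequality for the flux homomorphism and its converse}
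\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed symplectic surface of genus $l\ge 2$ and area $A$. We determine, up to finite covers and one borderline case, which fluxes occur for actions of closed surface groups on $S$ by symplectomorphisms isotopic to the identity. If the standard generators of a surface group of genus $h\geq 1$ have fluxes $a_i,b_i$, then $|\sum_i a_i\smile b_i|\le (h-1)A^2/(2l-2)$. Conversely, all classes that satisfy the strict inequality are realized by an action of a subgroup of finite index. If the inequality holds with a margin independent of $h$, almost all of them are realized by the whole group. The case $h=1$ of the inequality is the theorem of Kawasaki, Kimura, Matsushita and Mimura on commuting symplectomorphisms. As applications we compute the Gromov norm of the flux class of Kotschick and Morita, and the stable mixed commutator length of every commutator up to an error of $1/2$.
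\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Main theorem}

Let $S$ be a closed connected surface of genus $l\geq 2$ with a symplectic form $\omega$ of total area $A$. We write
\[
G=\Symp_0(S,\omega),\qquad N=\Ham(S,\omega),\qquad V=H^1(S;\RR),
\]
and denote the intersection form on $V$ by $\bb$. The flux homomorphism gives an exact sequence
\[
1\to N\to G\xrightarrow{\ \flux\ } V\to 1 .
\]
We say that a homomorphism $\Phi$ from a group to $V$ \emph{lifts} if $\Phi=\flux\circ\rho$ for some homomorphism $\rho$ to $G$, that is, if $\Phi$ is the flux of an action on $S$. For the group $\ZZ^2$ there is the following obstruction.

\begin{thm}[Kawasaki--Kimura--Matsushita--Mimura {\cite[Theorem~1.1]{KKMM}}]\label{thm:KKMM}
If $f,g\in G$ commute, then $\bb(\flux(f),\flux(g))=0$.
\end{thm}

In this paper we study the lifting problem for all closed surface groups. Let $\Sigma_h$ be the closed oriented surface of genus $h$, and let $\alpha_1,\beta_1,\dots,\alpha_h,\beta_h$ be standard generators of $\pi_1(\Sigma_h)$. For $\Phi\in\mathrm{Hom}(\pi_1(\Sigma_h),V)=V^{2h}$, put
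\[
Q(\Phi)=\sum_{i=1}^h\bb(\Phi(\alpha_i),\Phi(\beta_i)).
\]
Our main result says that this one number governs the problem. The threshold is expressed by the constant
\[
\kappa=\frac{2l-2}{A^2}.
\]

\begin{thm}[Main theorem]\label{thm:main}
Let $h\ge1$ and $\Phi\in\mathrm{Hom}(\pi_1(\Sigma_h),V)$.
\begin{enumerate}[$(1)$]
\item If $\kappa|Q(\Phi)|>h-1$, then $\Phi$ does not lift, and neither does its restriction to any subgroup of finite index.
\item If $\kappa|Q(\Phi)|<h-1$, then the restriction of $\Phi$ to some subgroup of finite index lifts. This holds for every subgroup of sufficiently large finite index that has the same image under $\Phi$ as $\pi_1(\Sigma_h)$.
\item There is a constant $C(l)$, depending only on $l$, with the following property. The homomorphisms that lift contain an open subset of $V^{2h}$ which has full Lebesgue measure in the region $\{\kappa|Q|\le h-C(l)\}$.
\end{enumerate}
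\end{thm}

For $h=1$, part (1) is Theorem~\ref{thm:KKMM}. The model for Theorem~\ref{thm:main} is the work of Milnor \cite{Mil} and Wood \cite{Wood}, who characterized flat plane bundles and flat circle bundles over $\Sigma_h$ by an inequality for the Euler number.

The number $Q(\flux\circ\rho)$ is the value on $\rho_*[\Sigma_h]$ of a class $\mathsf q\in H^2(G;\RR)$, where $G$ is regarded as a discrete group. Kotschick and Morita \cite{KM05,KM07} studied it as a characteristic class of foliated surface bundles. Since $N$ is perfect \cite{Ban}, every $\Phi$ lifts after sufficiently many handles with zero flux are added to $\Sigma_h$. This shows that $\mathsf q\neq0$, but it gives no control over the number of handles. Kawasaki, Kimura, Maruyama, Matsushita and Mimura obtained a non-zero bounded class pulled back from $V$ by means of Py's quasimorphism \cite{Py,KKMMM1}. In \cite{KKMMM2,KKMMM3} they related the flux to the bounded class of Reznikov \cite{Rez}.

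Part (1) of Theorem~\ref{thm:main} is a short computation with Reznikov's cocycle and a formula of Kotschick and Morita. The substance of the theorem is the converse. It shows that the constant produced by this computation is optimal, and that virtually there is no further obstruction, whatever the size, the rank or the arithmetic of the fluxes. We know of no earlier result in this direction.

Recall that the \emph{Gromov norm} of a real cohomology class of a group is the infimum of the supremum norms of the cocycles representing it.

\begin{cor}\label{cor:norm}
The Gromov norm of $\mathsf q$ equals $A^2/(8l-8)$.
\end{cor}

\begin{proof}[Proof modulo Theorem~$\ref{thm:main}$ and Proposition~$\ref{prop:euler}$]
Proposition~\ref{prop:euler} provides a representative of norm at most $1/(4\kappa)=A^2/(8l-8)$. The simplicial volume of $\Sigma_h$ is $4h-4$, so a representative of norm $D$ gives $|Q(\Phi)|\le(4h-4)D$ for every $\Phi$ that lifts. Theorem~\ref{thm:main}~(2) then forces $D\geq 1/(4\kappa)$.
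\end{proof}

\begin{remark}
We do not decide the borderline case $\kappa|Q(\Phi)|=h-1$. Nor do we know whether the passage to a subgroup in (2) is ever necessary. Theorem~\ref{thm:KKMM} is proved in \cite{KKMM} for homeomorphisms as well, whereas the present paper treats smooth actions only.
\end{remark}

\subsection{Strategy of the proof}

The derivative of an action is an $\SL_2(\RR)$-valued cocycle over $S$, and the absolute value of its average Euler number is $\kappa|Q|$. Milnor's bound for this average is part (1). To approach equality, we need actions whose derivative behaves like a Fuchsian representation on nearly all of $S$, although the maps are isotopic to the identity. Constructing them is the main step.

\begin{thm}[Almost extremal actions]\label{thm:A}
There is an absolute constant $C_0$ such that for every odd $n\ge3$ there is a homomorphism $\rho\colon\pi_1(\Sigma_h)\to G$ with
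\[
h\le (l-1)n+C_0l\qquad\text{and}\qquad \kappa|Q(\flux\circ\rho)|\ge (l-1)n-C_0l .
\]
\end{thm}

We start from the linear action of the level two congruence subgroup of $\mathrm{PSL}_2(\ZZ)$ on the pillowcase, and cut it off near the cone points. Transplanting linear maps from the pillowcase to other surfaces is an idea of Katok \cite{Kat}. With three of its cone points removed, the pillowcase is a pair of pants, and we embed it in $S$ with nearly full area. This gives an action of the fundamental group of a surface with boundary. Its boundary monodromy consists of twist maps and of errors with small support. We repeat the construction for each of the $2l-2$ pieces of a pants decomposition of $S$. The twists then cancel in pairs, and the boundary can be closed up with a number of handles independent of $n$.

To pass from these special actions to arbitrary fluxes, we consider the stable genus needed to realize a given class in $H_2(V)$. A Baire category argument shows that this seminorm is continuous, and commuting twists show that it depends only on $Q$. An averaging argument then confines the fluxes to any prescribed subgroup of $V$ at no extra cost. This yields (2). For (3) we combine an openness statement with the ergodicity of $\Sp(2h,\ZZ)$.

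\subsection{A version for stable mixed commutator length}

A \emph{mixed commutator} is an element $[f,x]=fxf^{-1}x^{-1}$ with $f\in G$ and $x\in N$. For $\phi\in N$, let $\mathrm{cl}_{G,N}(\phi)$ be the least number of mixed commutators with product $\phi$, and let $\scl_{G,N}(\phi)=\lim_n\mathrm{cl}_{G,N}(\phi^n)/n$. Kawasaki and Kimura \cite{KK} showed that $\scl_{G,N}$ is not bi-Lipschitz equivalent to the ordinary stable commutator length $\scl_G$. The general theory of this comparison is developed in \cite{KKMMM4}. We determine the discrepancy quantitatively.

\begin{thm}\label{thm:scl}
Let $r\geq1$, let $\phi=[f_1,g_1]\cdots[f_r,g_r]$ with $f_i,g_i\in G$, and put $q=\sum_i\bb(\flux(f_i),\flux(g_i))$. Then
\[
\bigl|\,\scl_{G,N}(\phi)-\kappa|q|\,\bigr|\le r-\tfrac12 .
\]
If $f,g\in G$ and $f$ commutes with $gfg^{-1}$, then
\[
\scl_{G,N}([f,g])=\kappa\,|\bb(\flux(f),\flux(g))| .
\]
\end{thm}

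The last formula applies to the commutators $[\sigma_{\mathcal A},\tau_{\mathcal A}]$ of \cite[Section~3]{KKMM}, on which $\scl_G$ vanishes.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects lemmas on commutators and computes Reznikov's class. Theorem~\ref{thm:A} is proved in Section~\ref{sec:construction}, Theorem~\ref{thm:main} in Section~\ref{sec:main}, and Theorem~\ref{thm:scl} in Section~\ref{sec:scl}.

Homology of a group always means homology of the underlying discrete group. Topological statements about diffeomorphisms refer to the $C^\infty$-topology. The product $\kappa Q$ does not change when $\omega$ is rescaled, so we may normalize $A$ whenever it is convenient.

\section{Preliminaries}\label{sec:prelim}

\subsection{Symplectic geometry of surfaces}

We use the following standard facts; see \cite{Ban,MS}. By Moser's argument, a compactly supported symplectomorphism of a connected surface lies in the identity component $\Symp_0^c$ as soon as it is smoothly isotopic to the identity with compact support. The group $G$ is contractible. Banyaga's theorem says that $N$ is simple. It also says that, for a connected open surface, the kernel of the Calabi homomorphism on the compactly supported Hamiltonian group is simple. In particular these groups are perfect.

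An \emph{annulus} in a symplectic surface is an embedding of $\RR/\ZZ\times I$, where $I$ is a compact interval, which pulls the symplectic form back to $d\theta\wedge ds$. Its \emph{core} is the oriented isotopy class of the circles $s=\mathrm{const}$. For a smooth function $u$ supported in the interior of $I$, the map $(\theta,s)\mapsto(\theta+u(s),s)$ extends by the identity. We call it the \emph{twist} with \emph{profile} $u$. It lies in $\Symp^c_0$. Up to a universal sign, its flux is $\int u$ times the Poincar\'e dual of the core. The change of coordinates $(\theta,s)\mapsto(-\theta,-s)$ allows us to reverse the core.

\begin{lem}\label{lem:annuli}
Two annuli in $S$ with the same domain and the same non-separating core differ by composition with an element of $G$. Such an annulus extends to one of any larger area less than $A$.
\end{lem}

\begin{proof}
Extend both annuli slightly. They differ by a diffeomorphism $f$ isotopic to the identity. The form $f^*\omega-\omega$ has integral zero and compact support in the complement of the first annulus. This complement is connected, so Moser's argument corrects $f$ there. Moser's theorem also provides annuli with the given core and any area less than $A$. Hence the second assertion follows from the first.
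\end{proof}

In the same way, two symplectic embeddings of a closed disc in a connected surface differ by an element of $\Symp_0^c$.

\subsection{Products of commutators}\label{subsec:comm}

In any group, if the factors of a product of $k$ elements are permuted and conjugated, the product is multiplied by at most $k$ commutators. Indeed, a permutation can be achieved by conjugating factors, and $yxy^{-1}=[y,x]x$.

\begin{lem}\label{lem:thin}
Let $K\subset S$ be an annulus with non-separating core, or a finite disjoint union of closed discs. Suppose that its area is less than $A/(4m+2)$. Then every product of $m$ commutators of elements of $G$ supported in $K$ is a product of two commutators in $G$.
\end{lem}

\begin{proof}
Discs can be joined by thin bands to a thin non-separating annulus. So we may assume that $K$ is a non-separating annulus of area $\eta<A/(2m+1)$. By Lemma~\ref{lem:annuli}, it extends to $\RR/\ZZ\times[0,(2m+1)\eta]$, and some $F\in G$ acts on $\RR/\ZZ\times[0,(2m-1)\eta]$ by $s\mapsto s+2\eta$. The sets $K,F(K),\dots,F^m(K)$ are disjoint.

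Now apply \cite[Theorem~2.2]{BIP}. It states that if the conjugates $F^iHF^{-i}$, $0\le i\le m$, of a subgroup $H$ commute pairwise, then every product of $m$ commutators in $H$ is a product of two commutators in the ambient group.
\end{proof}

\begin{lem}\label{lem:twists}
Let $T,T'\in G$ be twists whose cores are non-separating and agree up to orientation. If $\flux(TT')=0$, then $TT'$ is a product of $12$ commutators in $G$.
\end{lem}

\begin{proof}
We may assume that the cores agree. Put $c=A/4$ and fix an annulus $\RR/\ZZ\times[0,3c]$ with this core. Split each of the two profiles into five functions supported in intervals of length less than $c$. By Lemma~\ref{lem:annuli}, each of the ten resulting twists is conjugate to a twist of the fixed annulus with profile supported in $(0,c)$. So, up to ten commutators, $TT'$ is a twist of the fixed annulus with profile $u\in C_c^\infty((0,c))$ satisfying $\int u=0$.

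We write $u$ as a sum of two differences, following Meisters \cite{Mei}. Let $c'=c/\sqrt2$, and let $\bar u=\sum_{j\in\ZZ}u(\cdot-jc)$. This periodic function has mean zero. Since $\sqrt2$ is Diophantine, Fourier series give a smooth $c$-periodic function $\bar v$ with $\bar u=\bar v-\bar v(\cdot-c')$. By a partition of unity, $\bar v$ is the periodization of some $v\in C_c^\infty((0,2c))$. The function $u_1=u-v+v(\cdot-c')$ is supported in $(0,3c)$ and has periodization zero. Therefore $w=\sum_{j\ge0}u_1(\cdot-jc)$ is supported in $(0,2c)$, and
\[
u=\bigl(v-v(\cdot-c')\bigr)+\bigl(w-w(\cdot-c)\bigr).
\]
Twists with translated profiles are conjugate by Lemma~\ref{lem:annuli}. Hence each bracket is the profile of a commutator.
\end{proof}

The next lemma uses a category argument familiar from the theory of automatic continuity.

\begin{lem}\label{lem:discs}
There are closed discs $D_1,\dots,D_k\subset S$ such that every element of $N$ close enough to the identity has the form $[u_1,v_1]\cdots[u_k,v_k]$, where $u_j,v_j\in N$ are supported in $D_j$.
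\end{lem}

\begin{proof}
Write $N(D_1,\dots,D_k)$ for the set of such products. It is an analytic subset of the Polish group $N$, so it has the Baire property \cite[21.6]{Kec}. Choose a countable family of closed discs such that every closed disc in $S$ lies in one of them. The commutators of pairs supported in a common disc generate a non-trivial normal subgroup, which must be $N$. So countably many sets $N(D_1,\dots,D_k)$ cover $N$, and one of them, say $X$, is not meager. By Pettis's theorem \cite[9.9]{Kec}, the set $XX^{-1}=N(D_1,\dots,D_k,D_k,\dots,D_1)$ is a neighborhood of the identity.
\end{proof}

Representing $V$ linearly by closed $1$-forms and taking time-one maps, we obtain a continuous map $\sigma\colon V\to G$ with $\flux\circ\sigma=\mathrm{id}$ and $\sigma(0)=\mathrm{id}$. Given a closed disc, we may choose the forms to vanish near it. All the maps $\sigma(a)$ are then supported away from that disc.

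\subsection{Second homology and the Gromov seminorm}

For a group $H$, let $C_j(H)$ be the rational vector space spanned by the tuples $(g_0,\dots,g_j)\in H^{j+1}$, modulo simultaneous left translation and alternation. This complex computes $H_*(H;\QQ)$. Its $\ell^1$-norm $|\cdot|_1$ induces the Gromov seminorm $\|\cdot\|$ on homology.

A \emph{relation of genus $h$} in $H$ is an identity $\prod_{i=1}^h[f_i,g_i]=1$, or equivalently a homomorphism $\pi_1(\Sigma_h)\to H$. It defines a class in $H_2(H;\QQ)$. A one-vertex triangulation of $\Sigma_h$ gives a representing cycle with one term for each triangle. Concatenation of relations adds the classes, and reversal of the orientation changes the sign. It is well known \cite{BG,Cal} that
\begin{equation}\label{eq:norm}
\|z\|=\inf\ \frac4n\sum_j(h_j-1),
\end{equation}
where the infimum runs over $n\ge1$ and over finite families of relations, of genera $h_j\ge1$, whose classes add up to $nz$.

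For a subgroup $\Lambda\subset V$ put $G_\Lambda=\flux^{-1}(\Lambda)$. A relation in $G_\Lambda$ has the \emph{flux class}
\[
\sum_i\flux(f_i)\wedge\flux(g_i)\in\ext{\ZZ}\Lambda=H_2(\Lambda;\ZZ).
\]
We write $Q$ for the functional $a\wedge b\mapsto\bb(a,b)$ on any of the exterior squares that occur. Thus $\mathsf q=Q\circ\flux_*$. Since $H_1(N;\ZZ)=0$, the Lyndon--Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation}\label{eq:LHS}
H_2(N)\to H_2(G_\Lambda)\to H_2(\Lambda)\to0
\end{equation}
with integer or rational coefficients.

\subsection{Reznikov's cocycle}

Let $\HH$ be the space of positively oriented linear complex structures on $\RR^2$, with its $\SL_2(\RR)$-invariant metric of curvature $-1$. The signed area of geodesic triangles is an invariant alternating cocycle on $\HH$, bounded by $\pi$. The same applies to each tangent plane of $S$. For a Borel field $J$ of positively oriented complex structures on $S$, put
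\[
\varepsilon_J(g_0,g_1,g_2)=\frac1{4\pi}\int_S\Area(g_{0*}J,\,g_{1*}J,\,g_{2*}J)\,\omega .
\]
This is the cocycle of \cite{Rez}, and it satisfies
\begin{equation}\label{eq:bound}
|\varepsilon_J|\le A/4 .
\end{equation}
If $J'$ is another field, then $\varepsilon_J-\varepsilon_{J'}$ is the coboundary of the cochain obtained in the same way from the signed area of the quadrilateral $g_{0*}J,\,g_{1*}J,\,g_{1*}J',\,g_{0*}J'$. Hence for every $2$-chain $z$,
\begin{equation}\label{eq:change}
|\varepsilon_J(z)-\varepsilon_{J'}(z)|\le \tfrac A2\,|\partial z|_1 .
\end{equation}
In particular, the class $\varepsilon\in H^2(G;\RR)$ of $\varepsilon_J$ is independent of $J$.

\begin{prop}\label{prop:euler}
We have $\varepsilon=\pm A\kappa\,\mathsf q$. Consequently $4\kappa|\mathsf q(z)|\le\|z\|$ for every $z\in H_2(G;\QQ)$.
\end{prop}

\begin{proof}
Let $\rho\colon\pi_1(\Sigma_h)\to G$ be a relation with class $z$. Let $E=(\widetilde\Sigma_h\times S)/\pi_1(\Sigma_h)$ be its suspension, foliated by the images of the sets $\widetilde\Sigma_h\times\{x\}$. The form $\omega$ descends to a closed form $\Omega$ on $E$. Its kernel is tangent to the leaves, and $\Omega^2=0$. Let $e$ be the Euler class of the vertical tangent bundle. We compute $\int_Ee\wedge\Omega$ in two ways.

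The first computation is that of Kotschick and Morita \cite{KM07}. Since $G$ is contractible, $E\cong\Sigma_h\times S$. The class $[\Omega]$ has period $A$ on $S$ and some period $c$ on $\Sigma_h$. Its component in $H^1(\Sigma_h)\otimes V$ is $\pm\flux\circ\rho$, by \cite[Lemma~8]{KM05}. Thus $[\Omega]^2=0$ reads $2Ac\pm2\mathsf q(z)=0$. The class $e$ is pulled back from $S$, so
\[
\Bigl|\int_Ee\wedge\Omega\Bigr|=(2l-2)|c|=A\kappa|\mathsf q(z)|.
\]

For the second computation, consider the Hermitian line bundle over $\HH$ whose fiber at $J$ is $(\RR^2,J)$. It has an invariant unitary connection. The stabilizer of $J$ rotates $T_J\HH$ twice as fast as $\RR^2$, so the Euler form of this connection is $\pm\frac1{4\pi}$ times the area form $\mathrm{vol}_\HH$.

Choose a smooth complex structure on the vertical tangent bundle of $E$, that is, an equivariant family $(J_t)_{t\in\widetilde\Sigma_h}$. Pulling back the connection above by the maps $j_x\colon t\mapsto J_t(x)$ gives a unitary connection along the leaves. Extend it to a unitary connection in all directions. The product of its Euler form with $\Omega$ depends only on the restriction of that form to the leaves. Hence, for a fundamental domain $D\subset\widetilde\Sigma_h$,
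\[
\int_Ee\wedge\Omega=\pm\frac1{4\pi}\int_S\Bigl(\int_Dj_x^*\mathrm{vol}_\HH\Bigr)\omega .
\]
Take for $D$ a union of lifts of the triangles of a one-vertex triangulation. On each triangle, replace $j_x$ by the geodesic triangle with the same vertices. The integral changes by a sum of terms attached to oriented edges. After integration over $S$, these terms are invariant under $\pi_1(\Sigma_h)$, so they cancel. What remains is $\pm\varepsilon(z)$.

So the functionals $\varepsilon$ and $A\kappa\,\mathsf q$ on $H_2(G;\QQ)$ have the same absolute value, and therefore they agree up to sign. The last assertion follows from \eqref{eq:bound}.
\end{proof}

\section{Construction of almost extremal actions}\label{sec:construction}

In this section we normalize $A=2$ and fix an odd integer $n=2r+1\ge3$. The maps we construct depend on a small parameter $\delta>0$. The constants implicit in $O(\delta)$ and $O(\delta^2)$ may depend on $n$.

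\subsection{Construction on the pillowcase}

Let $\Pi$ be the quotient of $\RR^2$ by the maps $z\mapsto\pm z+w$, $w\in2\ZZ^2$. It is a sphere of area $2$ with four cone points, the images of $\ZZ^2$. Each is modeled on the cone $\mathcal C=\RR^2/\{\pm1\}$. The matrices
\[
U_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
U_2=\begin{pmatrix}1&0\\-2&1\end{pmatrix},\qquad
U_3=\begin{pmatrix}-1&2\\-2&3\end{pmatrix}
\]
satisfy $U_1U_2U_3=-1$ and generate the level two congruence subgroup $\Gamma\subset\mathrm{PSL}_2(\ZZ)$. The surface $\Gamma\backslash\HH$ is a sphere of area $2\pi$ with three cusps, which correspond to the $U_i$. The group $\Gamma$ acts on $\Pi$, fixes the cone points, and acts linearly near each of them.

For each $i$ there are linear coordinates $(x_i,y_i)$, obtained from the standard ones by an element of $\SL_2(\ZZ)$, in which
\[
U_i(x_i,y_i)=(x_i+2y_i,y_i).
\]
We take $y_1=y$, $y_2=x$ and $y_3=x-y$. We choose the sign convention in which $U_i$ is the time-one map of the Hamiltonian $y_i^2$ on $\RR^2$. In these coordinates, $\Pi$ is the cylinder $\RR/2\ZZ\times[0,1]$ with its boundary circles folded to arcs $I_i=\{y_i=0\}$ and $I_i'=\{y_i=1\}$. The arc $I_i$ joins the image $p_0$ of the origin to a cone point $p_i$, and $I_i'$ joins the other two cone points. The points $p_0,\dots,p_3$ are distinct.

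Let $P=\Pi\setminus\{p_1,p_2,p_3\}$. We smooth it at $p_0$ by the area-preserving chart $(R,\theta)\mapsto(R/\sqrt2,2\theta)$, written in polar coordinates. Then $P$ is an open symplectic pair of pants. Put $H=\Symp_0^c(P)$.

Fix a smooth function $\chi$ with $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. The time-one map of $\chi(|z|)\,y_i^2$ on $\mathcal C$ is the identity for $|z|\le1/2$, and it equals $U_i$ outside a compact set. By the \emph{rescaling} of a map $\psi$ of $\mathcal C$ we mean $z\mapsto\delta\psi(z/\delta)$. Let $a_i$ be the symplectomorphism of $P$ given by the rescaling of this time-one map near each cone point, and by $U_i$ elsewhere.

We now split $a_i$ into two commuting factors. Fix an even function $k\in C_c^\infty(\RR)$ with
\begin{equation}\label{eq:k}
k(y)=y^2\quad\text{for }|y|\le2,\qquad\int_\RR k=0 .
\end{equation}
Let $\chi_\delta$ equal $\chi(|z|/\delta)$ near each cone point and $1$ elsewhere. Let $s_i$ be the time-one map of the Hamiltonian that equals $\chi_\delta\,\delta^2k(y_i/\delta)$ near $I_i$, equals $\chi_\delta\,\delta^2k((y_i-1)/\delta)$ near $I_i'$, and vanishes elsewhere. Put
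\[
t_i(x_i,y_i)=\bigl(x_i+2y_i-\delta k'(y_i/\delta)-\delta k'((y_i-1)/\delta),\ y_i\bigr),\qquad0\le y_i\le1 .
\]
The set $\{\chi_\delta\neq1\}$ lies in the interior of the strips $|y_i|\le2\delta$ and $|y_i-1|\le2\delta$. On these strips $t_i=\mathrm{id}$ and $s_i=a_i$, and outside them all three maps are shears. Hence $a_i=t_is_i=s_it_i$.

The map $t_i$ is a Dehn twist about a curve parallel to the end $p_i$ of $P$. Let $d_i$ be a Dehn twist of the opposite handedness that rotates the circles $|z|=\mathrm{const}$ about $p_i$. We take it to be the rescaling of a fixed map supported in $0<|z|<1/2$, so it commutes with $t_i$ and $s_i$. By Moser's argument, the action-angle coordinates of $d_i$ and $t_i$ extend over the annulus between their supports. So $t_id_i$ is a twist in the sense of Section~\ref{sec:prelim}. Define
\[
f_i=a_id_i=(t_id_i)\,s_i\in H .
\]

Finally, let $\Gamma_n$ be the kernel of the homomorphism $\Gamma\to\ZZ/n$ that sends $U_1,U_2,U_3$ to $1,1,-2$. Since $n$ is odd, $\Gamma_n\backslash\HH$ has three cusps. Its area is $2\pi n$ and its genus is $r$. Standard generators of its fundamental group satisfy
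\begin{equation}\label{eq:fuchs}
\prod_{j=1}^r[X_j,Y_j]=\prod_{i=1}^3W_iU_i^nW_i^{-1}
\end{equation}
for suitable $W_i\in\Gamma$. Write $X_j,Y_j,W_i$ as words in $U_1,U_2,U_3$, and let $u_j,v_j,w_i\in H$ be the same words in $f_1,f_2,f_3$. Put
\[
\phi=\prod_{j=1}^r[u_j,v_j].
\]

\subsection{Properties of the boundary monodromy}

An annulus or a twist in $P$ is \emph{peripheral} if its core is parallel to an end of $P$.

\begin{definition}
A family of elements of $H$, indexed by $\delta$, is \emph{small} if there is a number $m$, independent of $\delta$, with the following property. Each member is a product of $m$ commutators of elements of $H$ supported in a common set of area $O(\delta)$, which is a peripheral annulus or a finite disjoint union of closed discs.

A \emph{corner map} is a family of symplectomorphisms of $P$, supported near the cone points, which at each cone point is the rescaling of a fixed compactly supported symplectomorphism of $\mathcal C\setminus\{0\}$.
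\end{definition}

Conjugation in $H$ preserves both peripheral twists and small families.

\begin{lem}\label{lem:corner}
A corner map that lies in $H$ is a product of four peripheral twists and four small families.
\end{lem}

\begin{proof}
The compactly supported mapping class group of $P$ is free abelian on the three peripheral Dehn twists. So for $i=1,2,3$, the model $\psi$ at $p_i$ belongs to $\Symp_0^c$ of the open annulus $\mathcal C\setminus\{0\}$. Multiplying by a twist of this annulus, we can make the flux of $\psi$ vanish. Multiplying by a Hamiltonian twist in the same coordinates, we can make its Calabi invariant vanish too. By Banyaga's theorem, $\psi$ is therefore a twist times a finite product of commutators of compactly supported Hamiltonian diffeomorphisms. The rescaling of this identity expresses the component at $p_i$ as a peripheral twist times a small family.

The model at $p_0$ is supported in a closed disc of the smoothed cone. Embed this disc symplectically in $\mathcal C\setminus\{0\}$, and use the rescaled embedding near $p_1$. This shows that the component at $p_0$ is conjugate in $H$ to a component of the kind already treated.
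\end{proof}

\begin{lem}\label{lem:strip}
There is an integer $M$ such that, for small $\delta$ with $1/\delta\in M\ZZ$, we have $s_i^n=B_iB_i'c_i$, where $B_i,B_i'$ are small and $c_i$ is a corner map.
\end{lem}

\begin{proof}
We treat the arcs $I_i$ and $I_i'$ in the same way and simultaneously. Magnify a neighborhood of the arc by the factor $L=1/\delta$, and write $(x,y)$ for the magnified coordinates, with the arc at $[0,L]\times\{0\}$. Away from a bounded neighborhood of the two endpoints, $s_i^n$ is the shear
\[
\tau(x,y)=(x+nk'(y),y).
\]
The size of that neighborhood and the displacement of $\tau$ do not depend on $\delta$. Choose $M$ much larger than both. Let $\beta$ be a smooth function supported in $[M/4,3M/4]$ and equal to $1$ on $[M/3,2M/3]$. Let $b$ be the time-$n$ map of $\beta(x)k(y)$. It is supported in a rectangle, and it agrees with $\tau$ near the line $x=M/2$.

Let $B_i$ be the product of the translates of $b$ by $jM$, for $0\le j<L/M$. Then $B_i^{-1}s_i^n$ is the identity near the lines $x=(j+\frac12)M$, so it splits into pieces with disjoint supports. The pieces at the endpoints do not depend on $\delta$ in the magnified coordinates, and they form a corner map $c_i$. The other pieces are translates of a single map $b'$, supported in a rectangle inside $\{|x|<M/2\}$. Let $B_i'$ be their product.

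The Calabi invariant of $b$ is $n\int\beta\int k$, which vanishes by \eqref{eq:k}. On the cylinder $\RR/M\ZZ\times\RR$ we have $\tau=bb'$. There $\tau$ is Hamiltonian with compact support, and its Calabi invariant is $nM\int k=0$. So the Calabi invariant of $b'$ vanishes as well. By Banyaga's theorem, $b$ and $b'$ are products of commutators supported in slightly larger rectangles. A product of copies of $b$, or of $b'$, in disjoint rectangles needs no more commutators than one copy does. In the original scale these rectangles have total area $O(\delta)$. Hence $B_i$ and $B_i'$ are small.
\end{proof}

\begin{prop}\label{prop:decomp}
For small $\delta$ with $1/\delta\in M\ZZ$, the map $\phi$ is a product of $41$ factors, each of which is a peripheral twist or a small family.
\end{prop}

\begin{proof}
A word in the $f_i$ is a corner map whenever the same word in the $U_i$ is trivial in $\Gamma$. Indeed, it is the identity outside an $O(\delta)$-neighborhood of the cone points, and near them it is the rescaling of the same word in the fixed models. So \eqref{eq:fuchs} and Lemma~\ref{lem:strip} give
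\[
\phi=c\prod_{i=1}^3w_if_i^nw_i^{-1}=c\prod_{i=1}^3w_i\,(t_id_i)^nB_iB_i'c_i\,w_i^{-1}
\]
with a corner map $c$. The four corner maps $c,c_1,c_2,c_3$ lie in $H$, because all other terms in their defining equations do. By Lemma~\ref{lem:corner} they contribute $32$ factors. There are nine further factors.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

Take a cycle with $2l-2$ vertices and double every second edge. Color each pair of doubled edges by $1$ and $2$, and the remaining edges by $3$. This trivalent graph is dual to a pants decomposition of $S$. All curves of the decomposition are non-separating, and every pair of pants has one boundary curve of each color.

Choose $\delta$ so small that the small factors in Proposition~\ref{prop:decomp} satisfy the area condition of Lemma~\ref{lem:thin}. All the maps, isotopies and annuli used above are supported in the interior of a compact pair of pants $P'\subset P$, whose area is less than $2=A$. By Moser's theorem, for each vertex $\nu$ there is a symplectic embedding $\iota_\nu\colon P'\to S$ whose image is isotopic to the corresponding pair of pants, and which sends the boundary circle around $p_i$ to the class of the curve of color $i$. The images of these embeddings overlap, which does no harm. Consider
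\[
\psi=\prod_\nu\iota_{\nu*}\phi=\prod_\nu\prod_{j=1}^r[\iota_{\nu*}u_j,\iota_{\nu*}v_j]\in G .
\]

\emph{Closing up the boundary.} By Proposition~\ref{prop:decomp}, $\psi$ is a product of $41(2l-2)$ factors. Each small factor is a product of two commutators, by Lemma~\ref{lem:thin}. Let $T$ be a twist factor of $\phi$ whose core is parallel to the end $p_i$. The edges of color $i$ match the vertices in pairs $\nu,\nu'$. The two pairs of pants induce opposite orientations on their common curve, so $\iota_{\nu*}T$ and $\iota_{\nu'*}T$ have opposite cores and opposite fluxes. Their product is a product of $12$ commutators, by Lemma~\ref{lem:twists}.

Reordering costs at most one commutator per factor. So $\psi$ is a product of $C_1l$ commutators, with an absolute constant $C_1$. We obtain a relation $\rho$ in $G$ of genus
\[
h=(2l-2)r+C_1l\le(l-1)n+C_1l .
\]

\emph{Evaluating the cocycle.} Triangulate the $4h$-gon so that each of the $2l-2$ blocks of $r$ commutators is cut off by a diagonal, and use the same triangulation in every block. The resulting cycle is
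\[
z=\sum_\nu\iota_{\nu*}z_0+z',
\]
where $z_0$ is a chain whose entries are fixed words in the $u_j,v_j$. Here $|\partial z_0|_1\le1$ and $|z'|_1\le C_2l$, with an absolute constant $C_2$.

Let $o\in\HH$ be the standard complex structure. Let $J_\nu$ be the field that equals $o$ on $\iota_\nu(P')$, in the flat charts of $\Pi$, and is arbitrary elsewhere. Outside $\iota_\nu(P')$ the integrand of $\varepsilon_{J_\nu}(\iota_{\nu*}z_0)$ vanishes. Inside, apart from a set of area $O(\delta^2)$, each entry of $z_0$ acts by the corresponding element of $\Gamma$. Therefore
\[
\varepsilon_{J_\nu}(\iota_{\nu*}z_0)=\frac{2}{4\pi}\,\mathcal A+O(\delta^2),
\]
where $\mathcal A$ is the sum of the signed areas $\Area(\gamma_0o,\gamma_1o,\gamma_2o)$ over the triangles of $z_0$, with $u_j,v_j$ replaced by $X_j,Y_j$. The number $\mathcal A$ does not depend on $\nu$.

To estimate $\mathcal A$, add two triangles that split the boundary edge into the three parabolic factors in \eqref{eq:fuchs}. Then cone each of the three new edges to the fixed point of its parabolic element. The result is a proper, piecewise geodesic map from a surface of genus $r$ with three punctures to $\Gamma_n\backslash\HH$. It induces an isomorphism of fundamental groups and respects the cusps. So it has degree $\pm1$ and total signed area $\pm2\pi n$. We added five triangles, and hence $|\mathcal A|\ge2\pi n-5\pi$.

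We may assume that $\delta$ was chosen to make the error $O(\delta^2)$ at most $1/2$. By \eqref{eq:change}, replacing $J_\nu$ with a fixed field $J$ changes the value on $\iota_{\nu*}z_0$ by at most $1$. Together with \eqref{eq:bound}, this gives
\[
|\varepsilon(z)|\ge(2l-2)(n-4)-C_2l/2 .
\]
Proposition~\ref{prop:euler} gives $\kappa|Q(\flux\circ\rho)|=|\varepsilon(z)|/2$, which completes the proof. \qed

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{The stable genus of a flux class}

For a subgroup $\Lambda\subset V$ and $\xi\in H_2(\Lambda;\QQ)$, put
\[
\|\xi\|_\Lambda=\inf\{\|z\| : z\in H_2(G_\Lambda;\QQ),\ \flux_*z=\xi\}.
\]
By \eqref{eq:LHS}, this is a finite seminorm on a rational vector space.

\begin{lem}\label{lem:kernel}
The kernel of $Q\colon\ext{\RR}V\to\RR$ is spanned by elements $a\wedge b$, where $a$ and $b$ are dual to disjoint simple closed curves. Every real multiple of such an element is the image of the flux class of a relation of genus one.
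\end{lem}

\begin{proof}
Let $a_1,b_1,\dots,a_l,b_l$ be dual to a standard system of curves. For $i\ne j$, the elements $a_i\wedge a_j$, $a_i\wedge b_j$ and $b_i\wedge b_j$ are of the required kind. So is $(a_i+a_j)\wedge(b_i-b_j)$, because the pair $(a_i+a_j,\,b_i-b_j)$ lies in the $\Sp(2l,\ZZ)$-orbit of $(a_i,a_j)$. Modulo the former elements, the latter equals $a_i\wedge b_i-a_j\wedge b_j$. These elements span the kernel. For the second assertion, use twists in disjoint annuli.
\end{proof}

\begin{prop}\label{prop:V}
For every $\xi\in H_2(V;\QQ)=\ext{\QQ}V$ we have $\|\xi\|_V=4\kappa|Q(\xi)|$.
\end{prop}

\begin{proof}
For $a,b$ near $0$, the element $[\sigma(a),\sigma(b)]$ is a product of $k$ commutators in $N$, by Lemma~\ref{lem:discs}. So $a\wedge b$ is the flux class of a relation of genus $k+1$. Fix a norm on $V$. Rational homogeneity gives a constant $C$ with
\[
\|a\wedge b\|_V\le C|a|\,|b|\qquad\text{for all }a,b\in V .
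\]
For $s\in\RR$ and $s'\in\QQ$ we have
\[
(sa)\wedge b-a\wedge(sb)=((s-s')a)\wedge b-a\wedge((s-s')b).
\]
Letting $s'$ tend to $s$, we see that the left-hand side has seminorm zero. Thus $\|\cdot\|_V$ descends to $\ext{\RR}V$. There it is continuous, and hence homogeneous over $\RR$.

By Lemma~\ref{lem:kernel} and \eqref{eq:norm}, the seminorm vanishes on the kernel of $Q$. So it equals $\lambda|Q|$ for some constant $\lambda$. Proposition~\ref{prop:euler} gives $\lambda\ge4\kappa$. The relations of Theorem~\ref{thm:A} satisfy $\lambda|Q|\le4h$, and letting $n\to\infty$ gives $\lambda\le4\kappa$.
\end{proof}

The next proof is an instance of Gromov's averaging over amenable covers \cite{Gro}.

\begin{prop}\label{prop:Lambda}
For every subgroup $\Lambda\subset V$ and every $\xi\in H_2(\Lambda;\QQ)$ we have $\|\xi\|_\Lambda=4\kappa|Q(\xi)|$.
\end{prop}

\begin{proof}
The lower bound follows from Proposition~\ref{prop:euler}. Let $\eta>0$. By Proposition~\ref{prop:V}, there is a cycle $u\in C_2(G)$ with $|u|_1<4\kappa|Q(\xi)|+\eta$ whose image in $H_2(V;\QQ)$ equals that of $\xi$. By \eqref{eq:LHS} for $\Lambda$, there is a cycle $u'\in C_2(G_\Lambda)$ whose class maps to $\xi$. By \eqref{eq:LHS} for $V$, we may add a cycle of $N$ to $u'$ so that $u'-u=\partial w$ for some $w\in C_3(G)$.

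Let $\widetilde C_*$ be the complex defined like $C_*(G)$, but with translations by $G_\Lambda$ only. It contains $C_*(G_\Lambda)$ and computes $H_*(G_\Lambda;\QQ)$. It induces the same seminorm, because an equivariant retraction $G\to G_\Lambda$ gives a chain retraction that does not increase norms. The abelian group $X=G/G_\Lambda$ acts isometrically on $\widetilde C_*$, with coinvariants $C_*(G)$.

Choose lifts $\tilde u,\tilde w$ of $u,w$ with $|\tilde u|_1=|u|_1$. The chain $u'-\tilde u-\partial\tilde w$ maps to zero in $C_2(G)$. So it is a finite sum $\sum_j(x_j-1)e_j$, with $x_j\in X$ and $e_j\in\widetilde C_2$. The average of this sum over a suitable F\o lner set $F\subset X$ has norm less than $\eta$. Hence the class
\[
z=\frac1{|F|}\sum_{x\in F}x\cdot[u']\in H_2(G_\Lambda;\QQ)
\]
satisfies $\|z\|\le|u|_1+\eta$. The action of $X$ on homology is induced by conjugation, which preserves the flux. So $\flux_*z=\xi$, and the proposition follows.
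\end{proof}

Now let $\Lambda$ be finitely generated, so that $\ext{\ZZ}\Lambda$ is free abelian. For $\xi\in\ext{\ZZ}\Lambda$, let $\gamma_\Lambda(\xi)$ be the least genus of a relation in $G_\Lambda$ with flux class $\xi$. It is finite by \eqref{eq:LHS}.

\begin{cor}\label{cor:stable}
We have $\lim_{d\to\infty}\gamma_\Lambda(d\xi)/d=\kappa|Q(\xi)|$.
\end{cor}

\begin{proof}
The limit exists by subadditivity. It is at least $\kappa|Q(\xi)|$ by Proposition~\ref{prop:euler} and \eqref{eq:norm}. Let $\eta>0$. By Proposition~\ref{prop:Lambda} and \eqref{eq:norm}, there are relations in $G_\Lambda$ of genera $h_1,\dots,h_p\ge1$ whose flux classes add up to some $n\xi$, with $\sum_j(h_j-1)\le n(\kappa|Q(\xi)|+\eta)$. Restrict each of them to a subgroup of index $d$, and concatenate. This gives $\gamma_\Lambda(dn\xi)\le d\sum_j(h_j-1)+p$. Now let $d\to\infty$ and $\eta\to0$.
\end{proof}

\subsection{Proof of parts (1) and (2)}

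In large genus, a surjection onto a lattice is determined by its class in second homology. This is a free abelian analogue of the classification of abelian covers of surfaces in \cite{Edm}. We include a proof.

\begin{lem}\label{lem:witt}
Let $\Lambda\cong\ZZ^p$ and $h\ge2p$. If two surjections $H_1(\Sigma_h;\ZZ)\to\Lambda$ send $\sum_i\alpha_i\wedge\beta_i$ to the same element of $\ext{\ZZ}\Lambda$, then they differ by an element of $\Sp(2h,\ZZ)$.
\end{lem}

\begin{proof}
Call a tuple in $H^1(\Sigma_h;\ZZ)$ \emph{primitive} if it is a basis of a direct summand. A surjection is a primitive tuple $v_1,\dots,v_p$, and its class in $\ext{\ZZ}\Lambda$ records the intersection numbers $v_i\cdot v_j$.

Any collection of fewer than $h$ vectors is orthogonal to some pair $x,y$ with $x\cdot y=1$. Indeed, the first vector lies in a unimodular plane. We project the others to its orthogonal complement and use induction.

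We construct $u_1,\dots,u_p$ with $v_i\cdot u_j=\delta_{ij}$ and $u_i\cdot u_j=0$. Suppose that $v_1,\dots,v_p,u_1,\dots,u_{j-1}$ is primitive. By unimodularity, some $u$ has the required products with these vectors. There are fewer than $h$ of them, so we may choose $x,y$ as above. Put $u_j=u+tx$, with $t\in\ZZ$ chosen so that $u_j\cdot y=1$. The product with $y$ vanishes on the earlier vectors, so the enlarged tuple is again primitive.

Put $e_i=v_i+\sum_{j<i}(v_i\cdot v_j)u_j$. Then $e_i\cdot e_j=0$ and $e_i\cdot u_j=\delta_{ij}$. So the vectors $e_i,u_i$ extend to a symplectic basis. In this basis, the coordinates of the $v_i$ depend only on the numbers $v_i\cdot v_j$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$~$(1)$ and $(2)$]
If $\Phi=\flux\circ\rho$, then Proposition~\ref{prop:euler} and \eqref{eq:norm} give
\[
4\kappa|Q(\Phi)|\le\|\rho_*[\Sigma_h]\|\le4(h-1).
\]
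Passing to a subgroup of index $d$ multiplies both $Q$ and $h-1$ by $d$. This proves (1).

Now suppose that $\kappa|Q(\Phi)|<h-1$. Let $\Lambda\cong\ZZ^p$ be the image of $\Phi$, and let $\xi=\Phi_*[\Sigma_h]\in\ext{\ZZ}\Lambda$. A subgroup of index $d$ is a surface group of genus $h_d=d(h-1)+1$. The restriction $\Phi'$ of $\Phi$ to it has class $d\xi$. Assume that $\Phi'$ maps onto $\Lambda$. For all large $d$, Corollary~\ref{cor:stable} gives
\[
\gamma_\Lambda(d\xi)+2p\le h_d .
\]
Take a relation in $G_\Lambda$ of genus $\gamma_\Lambda(d\xi)$ with flux class $d\xi$. Append the trivial commutators $[\sigma(a),\mathrm{id}]$, where $a$ runs over a basis of $\Lambda$. Then append copies of $[\mathrm{id},\mathrm{id}]$ until the genus is $h_d$.

The flux of the resulting relation $\rho$ maps onto $\Lambda$ and has class $d\xi$. By Lemma~\ref{lem:witt}, it differs from $\Phi'$ by an element of $\Sp(2h_d,\ZZ)$. This element is induced by an automorphism of $\pi_1(\Sigma_{h_d})$. Composing $\rho$ with that automorphism gives a lift of $\Phi'$.

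It remains to see that such subgroups exist. Since $h\geq2$, the group $\pi_1(\Sigma_h)$ surjects onto a free group of rank two, and hence onto the alternating group on $d\geq5$ letters. That group is perfect, so the kernel surjects onto $H_1(\Sigma_h;\ZZ)$. The preimage of a point stabilizer therefore has index $d$ and image $\Lambda$.
\end{proof}

\subsection{Proof of part (3)}

We normalize $A=1$. By Moser's theorem, $(S,\omega)$ then depends only on $l$. Let $D_1,\dots,D_k$ be the discs of Lemma~\ref{lem:discs}. For $\Phi\in V^{2h}$ put
\[
\Psi(\Phi)=\sum_i\Phi(\alpha_i)\wedge\Phi(\beta_i)\in\ext{\RR}V .
\]

\begin{lem}\label{lem:real}
There is a constant $C'(l)$ such that every $\xi\in\ext{\RR}V$ equals $\Psi(\flux\circ\rho)$ for some relation $\rho$ of genus at most $\kappa|Q(\xi)|+C'(l)$.
\end{lem}

\begin{proof}
Choose an odd $n\ge3$ such that $(l-1)n$ is within $3l$ of $\kappa|Q(\xi)|$, and take the relation of Theorem~\ref{thm:A}. By that theorem and part (1), its value of $\kappa|Q|$ is within $C_0l$ of $(l-1)n$. After reversing the orientation if necessary, its value of $Q$ differs from $Q(\xi)$ by an amount bounded in terms of $l$.

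As in the proof of Proposition~\ref{prop:V}, every sufficiently small real number is the value of $Q$ on a relation of genus $k+1$. Appending boundedly many of these, we reach the value $Q(\xi)$ exactly. The remaining difference lies in the kernel of $Q$. By Lemma~\ref{lem:kernel}, at most $\dim\ext{\RR}V$ relations of genus one remove it.
\end{proof}

\begin{lem}\label{lem:open}
If $\Phi_0\in V^{2h_0}$ lifts, then so does every element of $V^{2(h_0+k)}$ close enough to $(\Phi_0,0)$.
\end{lem}

\begin{proof}
Multiply the generators of a lift of $\Phi_0$ by values of $\sigma$, so that they acquire the first $2h_0$ prescribed fluxes. The product of their commutators becomes an element $e\in N$ close to the identity.

Let $a_j,b_j$, $1\le j\le k$, be the remaining prescribed fluxes. Choose sections $\sigma_j$ as in Subsection~\ref{subsec:comm}, supported away from $D_j$. Put
\[
r_j=[\sigma_j(a_j),\sigma_j(b_j)],\qquad R_j=r_j\cdots r_1,\qquad R_0=\mathrm{id}.
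\]
These elements of $N$ are close to the identity. By Lemma~\ref{lem:discs}, we can write $e^{-1}R_k^{-1}=\prod_j[u_j,v_j]$ with $u_j,v_j\in N$ supported in $D_j$. Define
\[
f_j=R_{j-1}^{-1}\,u_j\sigma_j(a_j)\,R_{j-1},\qquad g_j=R_{j-1}^{-1}\,v_j\sigma_j(b_j)\,R_{j-1}.
\]
These maps have fluxes $a_j$ and $b_j$. Disjointness of supports gives $[f_j,g_j]=R_{j-1}^{-1}[u_j,v_j]R_j$. Hence $e\prod_j[f_j,g_j]=e\bigl(\prod_j[u_j,v_j]\bigr)R_k=\mathrm{id}$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$~$(3)$]
Put $C(l)=C'(l)+2l+k$. We may assume that $h\ge C(l)$. Let $\mathcal L\subset V^{2h}$ be the interior of the set of homomorphisms that lift. It is invariant under $\Sp(2h,\ZZ)$. Let $\mathcal S\subset V^{2h}$ be the set of tuples that span $V$ over $\RR$. It is open and has full measure.

Dually, $\mathcal S$ consists of the linearly independent $2l$-tuples in $H^1(\Sigma_h;\RR)$, and $\Psi$ records their intersection numbers. Thus $\Psi|_{\mathcal S}$ is a submersion. By Witt's theorem, each of its fibers is a single orbit of $\Sp(2h,\RR)$. The stabilizer of a tuple is not compact, since it contains the transvections along any vector orthogonal to the tuple. By Moore's ergodicity theorem \cite[Theorem~2.2.6]{Zim}, the lattice $\Sp(2h,\ZZ)$ acts ergodically on every fiber.

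Let $\xi\in\ext{\RR}V$ satisfy $\kappa|Q(\xi)|\le h-C(l)$. Take the relation of Lemma~\ref{lem:real}. Append the commutators $[\sigma(a),\mathrm{id}]$, where $a$ runs over a basis of $V$, and then copies of $[\mathrm{id},\mathrm{id}]$ until the genus is $h-k$. Lemma~\ref{lem:open} now shows that $\mathcal L$ meets the fiber $\mathcal S\cap\Psi^{-1}(\xi)$. The intersection is open and invariant, so it has full measure in that fiber. Fubini's theorem finishes the proof.
\end{proof}

\section{Proof of the version for stable mixed commutator length}\label{sec:scl}

\begin{proof}[Proof of Theorem~$\ref{thm:scl}$]
Let $\Lambda\cong\ZZ^p$ be the group generated by the fluxes of the $f_i$ and $g_i$. Put $\xi=\sum_i\flux(f_i)\wedge\flux(g_i)$, so that $Q(\xi)=q$. The given expression for $\phi$ is a homomorphism to $G_\Lambda$ from the fundamental group of a surface of genus $r$ with one boundary circle.

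Let $n$ be odd. An $n$-cycle is a commutator in the symmetric group, so this surface has an $n$-fold cover with connected boundary, as in \cite{Cul}. The cover has genus $r_n=n(r-\frac12)+\frac12$. It expresses $\phi^n$ as a product of $r_n$ commutators in $G_\Lambda$. The flux vanishes on the boundary, and the cover extends to a map of degree $n$ between the capped surfaces. So the flux class of this expression, defined by the same formula as for relations, is $n\xi$.

Suppose that $\phi^n$ is a product of $m$ mixed commutators. These contribute nothing to the flux class. So we obtain a relation of genus $r_n+m$ on which $Q$ equals $nq$. Theorem~\ref{thm:main}~(1) gives $m\ge n\kappa|q|-r_n$. Dividing by $n$, we get
\[
\scl_{G,N}(\phi)\ge\kappa|q|-(r-\tfrac12).
\]

For the opposite bound, append to the expression for $\phi^n$ a relation in $G_\Lambda$ of genus $\gamma_\Lambda(-n\xi)$ with flux class $-n\xi$. Append also $2p$ trivial commutators that make the flux surjective onto $\Lambda$. We have written $\phi^n$ as a product of
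\[
m=r_n+\gamma_\Lambda(-n\xi)+2p
\]
commutators, with flux class zero. By Lemma~\ref{lem:witt}, an element of $\Sp(2m,\ZZ)$ carries this flux to a surjection that vanishes on all the generators $\beta_i$. That element is induced by a homeomorphism of the bordered surface which fixes the boundary. In the new generators, $\phi^n$ is a product of $m$ mixed commutators. Corollary~\ref{cor:stable} therefore gives
\[
\scl_{G,N}(\phi)\le\kappa|q|+(r-\tfrac12).
\]

Finally, suppose that $f$ commutes with $gfg^{-1}$. Then $[f,g]^n=[f^n,g]$ for all $n\geq1$. The case $r=1$ shows that $n\,\scl_{G,N}([f,g])$ is within $1/2$ of $n\kappa|\bb(\flux(f),\flux(g))|$. Letting $n\to\infty$ proves the last assertion.
\end{proof}

\end{document}
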